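# Schneider's conjecture on p-adic heights for almost all quadratic twists

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ be an elliptic curve whose 2-division field is not a cyclic cubic field, and let $p$ be any prime. We prove that the cyclotomic $p$-adic height pairing is non-degenerate for 100% of the quadratic twists of $E$. This holds for any fixed splitting of the Hodge filtration, including the canonical one. The main new tool is a transcendence bound: only $O(T^2)$ points of Néron–Tate height at most $T$, on all twists together, have $p$-adic height zero. We combine it with the recently announced 2-part of the Birch–Swinnerton-Dyer formula and Goldfeld's conjecture. We also prove that the height pairing is non-trivial on every elliptic curve over $\mathbb Q$ of rank at least 3.

## 1. Introduction

Let $E:y^2=f(x)=x^3+a_4x+a_6$ with $a_4,a_6\in\mathbb Z$ and discriminant $\Delta$. For squarefree $d\in\mathbb Z$, let $E_d$ be the twist $dy^2=f(x)$. Densities refer to ordering by $|d|$. We view each $E_d(\mathbb Q)$ inside
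$$\mathcal Q=\{P\in E(\overline{\mathbb Q}):x(P)\in\mathbb Q\}\cup\{O\},$$
and put $\hat h(P)=\lim n^{-2}h(x(nP))$.

Fix a prime $p$. The splittings of the Hodge filtration at $p$ are the lines spanned by $(x+c)\,dx/2y$ with $c\in\overline{\mathbb Q}_p$. Each gives a cyclotomic $p$-adic height $h_c$, which is a quadratic form on every $E_d(\mathbb Q)$. At a good ordinary or multiplicative prime there is a canonical $c$. Schneider [Sc] conjectured that the canonical height is non-degenerate.

### Previous results

- For CM curves, Bertrand [Be] proved that the canonical height of a non-torsion rational point is non-zero. Burungale and Disegni [BD] proved generic non-vanishing for CM abelian varieties in anticyclotomic towers.
- At supersingular primes the two Frobenius splittings are conjugate, and both heights are non-trivial in positive rank [Ko].
- For non-CM curves at ordinary primes, the general results say that *at least one of the two* Frobenius heights is non-trivial. See Büyükboduk–Pollack–Sasaki [BPS] and Adachi–Katagiri–Shii [AKS], whose difference formula is our starting point. They do not say which one. As [AKS] stress, even non-triviality of the canonical height is open.
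- There are numerical verifications [MST, SW], and Wuthrich [Wu] uses $p$-adic continuity in families with given sections.

I know of no density-one result for a non-CM curve at an ordinary prime.

### New results

**Theorem A.** Suppose $\operatorname{Gal}(\mathbb Q(E[2])/\mathbb Q)\not\cong\mathbb Z/3\mathbb Z$; this holds, for example, if $\Delta$ is not a square. Let $p$ be any prime and $c\in\overline{\mathbb Q}_p$. The number of squarefree $|d|\le X$ such that $E_d$ has analytic rank one and $h_c$ vanishes on $E_d(\mathbb Q)$ is
$$O\big(X(\log X)^{-1/6400}\big).$$
Consequently $h_c$ is non-degenerate on $E_d(\mathbb Q)$ for a set of $d$ of density one.

Half of all twists have rank one, so the last assertion is far from vacuous.

**Corollary B.** For $E$ and $p$ as in Theorem A, the following hold outside a set of $d$ of density zero.

1. If $E_d$ is good ordinary or multiplicative at $p$, then Schneider's conjecture holds for $E_d$.
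2. If $p$ is odd and $E_d$ is good ordinary or non-split multiplicative at $p$, then, as predicted in [MTT],
$$\operatorname{ord}_{s=1}L_p(E_d,s)=\operatorname{rank}E_d(\mathbb Q).$$
3. Whenever the two Frobenius heights of [AKS] are defined for $E_d$, *both* are non-degenerate on $E_d(\mathbb Q)$.

At non-split primes we save a power of $X$ and need no hypothesis on $E[2]$.

**Theorem C.** Let $E$ have multiplicative reduction at $p$. Consider the squarefree $|d|\le X$ for which $E_d$ has analytic rank one and non-split multiplicative reduction at $p$. There are $\gg X^{1-\varepsilon}$ of them, and Schneider's conjecture fails for at most $O(X^{2/3+\varepsilon})$.

The lower bound here is essentially that of [PP]. Theorems A and C both rest on the following count.

**Theorem D.** For every $E$, $p$, $c$ and $T\ge1$,
$$\#\{P\in\mathcal Q\text{ non-torsion}:\ \hat h(P)\le T,\ h_c(P)=0\}\ll T^2 .$$
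If $|j(E)|_p>1$ and $c$ is the splitting given by Tate's theta function (§3), the bound improves to $O(T)$.

Our last result concerns individual curves.

**Theorem E.** Let $E/\mathbb Q$ have rank $r$, and let $p$ be any prime. For every $c$, the form $h_c$ on $E(\mathbb Q)\otimes\overline{\mathbb Q}_p$ has rank at least $r/2-1$. In particular it is non-trivial whenever $r\ge3$.

### Recent inputs and limitations

Theorem A and Corollary B use two results from 2026 preprints, which I quote without reproving.

**(I)** [O1, Theorem 1.1], with Gross–Zagier and Kolyvagin. If $E'/\mathbb Q$ has analytic rank one, then
$$Q_{E'}=\frac{L'(E',1)\,(\#E'(\mathbb Q)_{\rm tors})^2}{\Omega_{E'}\operatorname{Reg}_{E'}\prod_\ell c_\ell(E')}$$
is a positive rational number, and $v_2(Q_{E'})=v_2(\#\text{Ш}(E'))$. We use only $v_2(Q_{E'})\ge0$.

**(II)** [O2, Theorem 1.2], building on Smith [Sm]. For every $E/\mathbb Q$, the twists of analytic rank zero and those of analytic rank one each have density $1/2$.

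Theorems C, D and E use neither input. We do not prove Schneider's conjecture for a prescribed non-CM curve. The proof of Theorem A does not reach the cyclic cubic case, for a reason given in §6.

### The idea

A generator of a rank one twist with $|d|\le X$ has height roughly $X^{1/2}$ at most. Theorem D then allows about $X$ exceptions, which is the trivial bound, so powers of $\log X$ decide the matter. Typically $L'(E_d,1)\le(\log X)^{1/2+o(1)}$, while the Tamagawa product is at least $(\log X)^{\frac56\log2-o(1)}$. The argument succeeds because $\frac56\log 2=0.5776\ldots>\frac12$.

Throughout, $\ell$ denotes a prime and $\varepsilon>0$ is arbitrarily small. Implied constants may depend on $E,p,c,\varepsilon$.

## 2. Heights and integer points on an analytic curve

Fix $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. Let $\wp(z),\sigma(z)\in\mathbb Q((z))$ be the Weierstrass functions of $(E,dx/2y)$, and let $z(P)$ be the $p$-adic elliptic logarithm. For $c\in\mathbb Q_p$ put
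$$\sigma_c(z)=\sigma(z)e^{-cz^2/2},\qquad \gamma_c(z)=\big(\sigma_c(z)^2\wp(z),\ \sigma_c(z)^2\big)=(1+\cdots,\ z^2+\cdots).$$
Both coordinates are power series in $z^2$ over $\mathbb Q_p$ that converge near $0$. Fix a large integer $k$. In the variable $w=z^2/p^k$, both lie in $\mathbb Z_p[[pw]]$.

Call a non-torsion $P\in\mathcal Q$ *deep* if $x(P)=A/B$ in lowest terms with $2\Delta p^k\mid B$. There is a single integer $m\ge1$ such that $mP$ is deep for every non-torsion $P\in\mathcal Q$. Indeed, for $\ell\mid2\Delta p$ there are finitely many extensions $F/\mathbb Q_\ell$ of degree at most two, and each $E(F)$ is profinite.

Let $P$ be deep. Inverting $1/\wp=z^2+\cdots$ shows that $z(P)^2\in p^k\mathbb Z_p$. Therefore
$$(A,B)=\upsilon\cdot\gamma_c(z(P))\quad\text{for some }\upsilon\in\mathbb Z_p^\times,\qquad\text{and we set}\quad h_c(P)=\log_p\upsilon. \tag{1}$$

Write $x(nP)=\phi_n(x)/\psi_n^2(x)$ using the division polynomials, and put
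$$\Phi_n(A,B)=\big(B^{n^2}\phi_n(A/B),\ B^{n^2}\psi_n^2(A/B)\big).$$
This is a pair of integral forms of degree $n^2$. The identity $\sigma(nz)^2=\psi_n^2\,\sigma(z)^{2n^2}$ gives
$$\Phi_n(\gamma_c(z))=\gamma_c(nz). \tag{2}$$

For deep $P$, the vector $\Phi_n(A,B)$ is primitive and $nP$ is deep. To see this, note that $\Phi_n(A,B)\equiv(A^{n^2},0)\pmod B$. At a prime $\ell\nmid B$ the model has good reduction, so $\phi_n$ and $\psi_n^2$ have no common zero modulo $\ell$.

Thus replacing $P$ by $nP$ replaces $\upsilon$ by $\upsilon^{n^2}$. We extend $h_c$ to $\mathcal Q$ by $h_c(P)=h_c(mP)/m^2$, with value zero on torsion. Clearly
$$h_c(P)=h_0(P)+c\,z(P)^2. \tag{3}$$
This is the difference formula, and it defines $h_c$ for all $c\in\overline{\mathbb Q}_p$.

Up to a non-zero constant, $h_c$ is the usual height on $E_d(\mathbb Q)$. That height is given by the same expression $\log_p(B/\sigma^2)$ on a minimal model of $E_d$; see [MST], [SW, §4] and [Ko, Theorem 4.8]. Passing to that model replaces $x$ by $\kappa x+\kappa'$ with $\kappa,\kappa'\in\mathbb Q$. For a sufficiently divisible multiple of $P$, this divides both $B$ and $\sigma^2$ by $\pm\kappa$.

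The canonical and Frobenius splittings of $E_d$ depend only on the class of $d$ in $\mathbb Q_p^\times/\mathbb Q_p^{\times2}$. So they involve only finitely many values of $c$.

## 3. Proof of Theorem D

The first step of the next lemma is the auxiliary polynomial of Schneider's method, as used for counting in [Su]. The second step is in the spirit of the Masser–Wüstholz zero estimates. It extrapolates on each irreducible factor separately, which gives the exponent 2 with no logarithmic loss.

**Lemma 3.1.** Let $\Phi$ be a pair of polynomials in $\mathbb Z[X,Y]$ of degree at most 4. Let $1\le\rho\le T$ be integers. Let $\gamma=(\gamma_1,\gamma_2)$, where $\gamma_1,\gamma_2\in p^{-T}\mathbb Z_p[[p^\rho w]]$ are algebraically independent over $\mathbb Q$. Suppose $\Sigma\subset\mathbb Z^2\cap\gamma(\mathbb Z_p)$ is stable under $\Phi$, and that every $\Phi$-orbit in $\Sigma$ is infinite. Then
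$$\Sigma(T)=\{v\in\Sigma:\|v\|_\infty\le p^T\}$$
has $O_\Phi((T/\rho)^2)$ elements.

*Proof. Step 1: an auxiliary polynomial.* Put $M=\lceil60T/\rho\rceil$. If $F\in\mathbb Z[X,Y]$ has degree at most $M$, then $p^{MT}F\circ\gamma\in\mathbb Z_p[[p^\rho w]]$. The image of this ring in $(\mathbb Z/p^{5MT})[[w]]$ has cardinality at most
$$p^{5MT(5MT/\rho+1)}\le p^{30M^2T^2/\rho}\le p^{M^3T/2}.$$
More than $p^{M^3T/2}$ such polynomials have all coefficients in $[0,p^{MT}]$. Subtracting two with the same image gives $F\neq0$ with coefficients at most $p^{MT}$ in absolute value and
$$F\circ\gamma\in p^{4MT}\mathbb Z_p[[w]].$$

Let $\|F\|_1$ be the sum of the absolute values of the coefficients. There are at most $2^M$ monomials, so $\|F\|_1\le p^{2MT}$. For $v\in\Sigma(T)$, the integer $F(v)$ is divisible by $p^{4MT}$ and satisfies $|F(v)|\le p^{3MT}$. Hence $F$ vanishes on $\Sigma(T)$.

*Step 2: the irreducible factors.* Let $G_i$ be the non-constant irreducible factors of $F$ in $\mathbb Z[X,Y]$. Write $\delta_i=\deg G_i$ and $\|G_i\|_1=p^{H_i}$. The Mahler measure $\mathsf M$ is multiplicative, and every non-zero $G\in\mathbb Z[X,Y]$ satisfies $1\le\mathsf M(G)\le\|G\|_1\le4^{\deg G}\mathsf M(G)$. Therefore
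$$\sum\delta_i\le M,\qquad\sum H_i\le2M+2MT\le4MT. \tag{4}$$

Let $R_i$ be the number of zeros of $G_i$ in $\Sigma(T)$. Choose $C=C(\Phi)$ with $\|\Phi(v)\|_\infty\le p^{CT}$ on $\Sigma(T)$. We claim that
$$R_i\le\max\Big\{4\delta_i^2,\ \frac{H_i+(C+1)\delta_iT}{\rho}\Big\}. \tag{5}$$

The series $p^{\delta_iT}G_i\circ\gamma\in\mathbb Z_p[[p^\rho w]]$ vanishes at $R_i$ distinct points $w_j\in\mathbb Z_p$. So it is divisible in this ring by $\prod_jp^\rho(w-w_j)$. It follows that
$$v_p(G_i(v))\ge\rho R_i-\delta_iT\qquad\text{for every }v\in\Sigma .$$

Suppose $R_i$ exceeds the second term in (5). For $v\in\Sigma(T)$ we have $\Phi(v)\in\Sigma$ and $|G_i(\Phi(v))|\le p^{H_i+C\delta_iT}$. Hence $G_i(\Phi(v))=0$. So $G_i$ and $G_i\circ\Phi$ have at least $R_i$ common zeros.

If $G_i$ divided $G_i\circ\Phi$, it would vanish on an infinite orbit in $\gamma(\mathbb Z_p)$. Strassmann's theorem would give $G_i\circ\gamma=0$, contrary to algebraic independence. So the two polynomials are coprime, and Bézout's theorem gives $R_i\le4\delta_i^2$. This proves (5).

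Summing (5) and using (4) gives $\#\Sigma(T)\le4M^2+(C+5)MT/\rho$. ∎

**Lemma 3.2.** The coordinates of $\gamma_c$ are algebraically independent over $\mathbb Q$.

*Proof.* Otherwise $\sigma_c^2$ is algebraic over $\mathbb Q(\wp)$, and so is $\sigma_c'/\sigma_c=\zeta(z)-cz$. Embed $\mathbb Q(c)$ in $\mathbb C$. Then $\zeta(z)-cz$ takes finitely many values on a general coset of the period lattice, so its quasi-periods vanish. It is thus an elliptic function with a single simple pole, which is impossible. ∎

*Proof of Theorem D.* If $c\notin\mathbb Q_p$, the set is empty by (3), because $h_0(P)\in\mathbb Q_p$ and $z(P)^2\in\mathbb Q_p^\times$. So let $c\in\mathbb Q_p$.

Let $\Sigma$ be the set of those vectors $\gamma_c(z(P))$, with $P$ deep, that are primitive vectors of $\mathbb Z^2$. By §2, $\Sigma$ is stable under $\Phi=\Phi_2$. Its orbits are infinite because deep points are non-torsion.

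Suppose $P$ is non-torsion and $h_c(P)=0$. The unit $\upsilon$ attached to $mP$ in (1) is a root of unity in $\mathbb Z_p$, so $\upsilon^n=1$ for $n=2(p-1)$. By (2), $\gamma_c(z(nmP))\in\Sigma$. This vector determines $x(nmP)$, so it arises from boundedly many $P$. Moreover
$$\log\|\gamma_c(z(nmP))\|_\infty=h(x(nmP))=(nm)^2\hat h(P)+O(1).$$
Lemma 3.1 with $\rho=1$ now gives the bound $O(T^2)$.

Next let $|j(E)|_p>1$, with Tate parameter $q$. Put
$$\theta(u)=(u-2+u^{-1})\prod_{n\ge1}\frac{(1-q^nu)^2(1-q^nu^{-1})^2}{(1-q^n)^4}.$$
Under the Tate uniformisation, $z^2=\kappa(\log u)^2$ for some $\kappa\in\mathbb Q_p^\times$. The Tate splitting is the $c$ for which $\sigma_c(z)^2=\kappa\theta(u)$. It gives the canonical height on the non-split multiplicative twists [SW, §4].

For this $c$, each coordinate of $\gamma_c$ is a Laurent series $g=\sum b_nu^n$ over $\mathbb Q_p$ that converges on all of $\mathbb G_m$. It satisfies
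$$g(u^{-1})=g(u),\qquad g(qu)=q^{-1}u^{-2}g(u).$$
Hence $b_{-n}=b_n$ and $b_{n+2}=q^{n+1}b_n$. Uniformly in $\rho$, this gives
$$v_p(b_n)\ge n^2/4-O(1)\ge\rho|n|-\rho^2-O(1).$$

Now use the parameter $w=u+u^{-1}-2$. It is a power series in $z^2$ over $\mathbb Q_p$, so it lies in $\mathbb Z_p$ at deep points when $k$ is large. Since $u^n+u^{-n}$ is an integer polynomial of degree $n$ in $w$, we get $g\in p^{-\rho^2-O(1)}\mathbb Z_p[[p^\rho w]]$. For large $T$, Lemma 3.1 applies with $\rho=\lfloor\sqrt{T/2}\rfloor$ and gives $O(T)$. ∎

## 4. The height of a generator

Every squarefree integer can be written as $d_0d$, where $d_0$ is a signed divisor of $6\Delta$, and $d\equiv1\pmod4$ is prime to $6\Delta$. We treat each $d_0$ separately, and in §§4–5 we rename $E_{d_0}$ as $E$. Let $N$ be its conductor and put $N_0=24|\Delta|N$. The remaining parameters $d$ fall into finitely many *families*
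$$\mathcal F=\{d\ne1\text{ squarefree}:\ d\equiv d_1\ (\mathrm{mod}\ N_0),\ dd_1>0\}.$$

Write $\chi_d=(\frac d\cdot)$. The root number of $E_d$ is that of $E$ times $\chi_d(-N)$, so it is constant on $\mathcal F$. From now on $\mathcal F$ is a family with root number $-1$.

**Lemma 4.1.** There are a real constant $C\ne0$ and points $y_d\in E_d(\mathbb Q)$, for $d\in\mathcal F$, such that
$$\hat h(y_d)=C\,|d|^{1/2}L'(E_d,1).$$
In particular, the non-zero values $L'(E_d,1)$ all have the same sign.

*Proof.* Consider fundamental discriminants $D\ne1$ with $Dd_1<0$ such that $Dd_1$ is a square unit in $\mathbb Z_\ell$ for all $\ell\mid N_0$. The twists $E_D$ have root number $+1$. By [FH, Theorem B] we can fix one with $L(E_D,1)\neq0$. By Kolyvagin, $E_D(\mathbb Q)$ is finite.

For $d\in\mathcal F$, put $K=\mathbb Q(\sqrt{dD})$ and $g=\gcd(d,D)$. The field $K$ is imaginary, has discriminant $D_K=dD/g^2$, and has units $\pm1$. All primes dividing $N$ split in $K$. The extension $K(\sqrt d)/K$ corresponds to a ring class character $\chi$ of conductor $g$, and $L(E,\chi,s)=L(E_d,s)L(E_D,s)$.

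Let $Y\in E(K(\sqrt d))$ be the $\chi$-weighted sum of the Heegner points of conductor $g$. Under these hypotheses, the Gross–Zagier formula [CST, Theorem 1.1] reads
$$L'(E_d,1)L(E_D,1)=C_E\,|D_Kg^2|^{-1/2}\,\hat h(Y),$$
where $C_E>0$ depends only on $E$ and its modular parametrisation.

Let $\iota$ be the automorphism that fixes $\sqrt d$ and negates $\sqrt D$. Then $y_d=Y+\iota Y$ lies in $E_d(\mathbb Q)$, and $Y-\iota Y\in E_D(\mathbb Q)$ is torsion. So $\hat h(y_d)=4\hat h(Y)$. ∎

For $\ell\mid d$, the curve $E_d$ has Kodaira type $I_0^*$. By Tate's algorithm its Tamagawa number is
$$t(\ell)=1+\#\{\text{roots of }f\text{ in }\mathbb F_\ell\}\in\{1,2,4\}.$$
Put $t(d)=\prod_{\ell\mid d}t(\ell)$.

**Lemma 4.2.** Let $d\in\mathcal F$ with $L'(E_d,1)\neq0$, and let $P_d$ generate $E_d(\mathbb Q)$ modulo torsion. Then
$$\hat h(P_d)\ll|d|^{1/2}|L'(E_d,1)|. \tag{6}$$
Using (I), we have moreover
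$$\hat h(P_d)\ll|d|^{1/2}|L'(E_d,1)|\,/\,t(d). \tag{7}$$

*Proof.* The rank is one by Gross–Zagier and Kolyvagin. So $\hat h(y_d)=n_d^2\,\hat h(P_d)$ for a non-zero integer $n_d$, which gives (6).

Since $d$ is a fundamental discriminant prime to $6N$, the product $\Omega_0=|d|^{1/2}\Omega_{E_d}$ is constant on $\mathcal F$. Thus
$$n_d^2=C\Omega_0\cdot Q_{E_d}\cdot\frac{\prod_\ell c_\ell(E_d)}{(\#E_d(\mathbb Q)_{\rm tors})^2}.$$
This identity shows that the constant $C\Omega_0$ is rational. The torsion is bounded, and $v_2(Q_{E_d})\ge0$. Hence $v_2(n_d^2)\ge v_2(t(d))-O(1)$. As $t(d)$ is a power of 2, we get $n_d^2\gg t(d)$. ∎

Let $G$ be the Galois group of $f$. Let $\mu_G$ be the average over $g\in G$ of $\log(1+\#\{\text{roots fixed by }g\})$:

| $G$ | $1$ | $\mathbb Z/2$ | $S_3$ | $\mathbb Z/3$ |
|---|---|---|---|---|
| $\mu_G/\log2$ | $2$ | $3/2$ | $5/6$ | $2/3$ |

**Lemma 4.3.** Fix $0<\tau<1$. For all but $O(X(\log X)^{-\tau^2/4})$ of the $d\in\mathcal F$ with $|d|\le2X$, we have $t(d)\ge(\log X)^{\mu_G-\tau}$.

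*Proof.* For $s>0$ we have $t(\ell)^{-s}\le1-s\log t(\ell)+s^2$. The standard upper bound for multiplicative functions [HT, Theorem 01] and Chebotarev's theorem give
$$\sum_{d\in\mathcal F,\ |d|\le 2X}t(d)^{-s}\ll\frac X{\log X}\exp\Big(\sum_{\ell\le2X,\ \ell\nmid N_0}\frac{t(\ell)^{-s}}\ell\Big)\ll X(\log X)^{-s\mu_G+s^2}.$$
So the number of exceptions is $\ll X(\log X)^{s^2-s\tau}$. Take $s=\tau/2$. ∎

## 5. The typical size of the central derivative

**Proposition 5.1.** Fix $0<\tau<1$. For all but $O(X(\log X)^{-\tau^2/2})$ of the $d\in\mathcal F$ with $X\le|d|\le2X$,
$$|L'(E_d,1)|\ll(\log X)^{1/2+2\tau}.$$

The method is that of Radziwiłł and Soundararajan [RS] for central values, with a first moment in the style of Iwaniec [Iw]. Hua [Hu] has a related result for derivatives over imaginary quadratic fields. We need all families and a quantitative bound, so we give the proof.

### 5.1. Preliminaries

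Put $\lambda(n)=a_n(E)/\sqrt n$ and $e(x)=e^{2\pi ix}$. For any integer $d\equiv1\pmod4$ prime to $N_0$, put $L(s,d)=\sum\lambda(n)\chi_d(n)n^{-s}$ and
$$\mathcal A(d)=\frac2{2\pi i}\int_{(2)}L(\tfrac12+s,d)\Big(\frac{\sqrt N|d|}{2\pi}\Big)^s\Gamma(1+s)\frac{ds}{s^2}
=2\sum_n\frac{\lambda(n)\chi_d(n)}{\sqrt n}V\Big(\frac n{\sqrt N|d|}\Big),$$
where $V(y)=\int_{2\pi y}^\infty e^{-t}\,dt/t$. For $d\in\mathcal F$, the functional equation gives $\mathcal A(d)=L'(E_d,1)$.

Heath-Brown's quadratic large sieve [HB] gives the standard bound
$$\sum_{|d|\le X,\ d\text{ squarefree}}|L(\tfrac12+s,d)|^2\ll X^{1+\varepsilon}(1+|s|)^{O(1)}\qquad(0\le\operatorname{Re}s\le1). \tag{8}$$
Moving the contour in $\mathcal A(d)$ to $\operatorname{Re}s=\varepsilon$, we deduce
$$\sum_{d\in\mathcal F,\ |d|\le X}|L'(E_d,1)|^2\ll X^{1+\varepsilon}. \tag{9}$$

If $g$ is periodic modulo $Q$ and $|g|\le1$, then
$$\sum_{n\le y}\mu^2(n)\lambda(n)g(n)\ll Qy^{4/5}. \tag{10}$$
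To see this, write $\mu^2(n)=\sum_{b^2\mid n}\mu(b)$ and bound the terms with $b>y^{1/4}$ trivially. For the other terms, expand $g$ and the condition $b^2\mid n$ in additive characters. Then apply Wilton's uniform bound $\sum_{n\le y}\lambda(n)e(n\vartheta)\ll y^{1/2}\log2y$.

Let $\mathbb X$ be a random completely multiplicative function with independent values at primes, defined as follows. For $\ell\mid N_0$, set $\mathbb X(\ell)=\chi_{d_1}(\ell)$. For other $\ell$, let $\mathbb X(\ell)$ be $0$ with probability $1/(\ell+1)$, and otherwise $\pm1$ with equal probability. Put
$$L_\ell(s)=\sum_{j\ge0}\frac{\lambda(\ell^j)\mathbb X(\ell)^j}{\ell^{j(1/2+s)}},\qquad
Z(s,u)=\sum_n\frac{\lambda(n)\,\mathbb E[\mathbb X(nu)]}{n^{1/2+s}}=\prod_\ell\mathbb E\big[L_\ell(s)\mathbb X(\ell)^{v_\ell(u)}\big].$$

For $\ell\nmid N_0u$ and $\operatorname{Re}s\ge-1/8$, the Euler factor is $1+\lambda(\ell^2)\ell^{-1-2s}+O(\ell^{-3/2})$. So in this half-plane $Z(s,u)$ is the entire function $L(1+2s,\operatorname{Sym}^2E)$, in the analytic normalisation, times a holomorphic function that is $O(u^\varepsilon)$. Also $Z(0,1)\neq0$, since $L(1,\operatorname{Sym}^2E)\neq0$ and $L_\ell(0)>0$.

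Fix a smooth $W\ge0$ supported in $[1/2,3]$, with $W\ge1$ on $[1,2]$. Put
$$H(s)=\frac2{N_0}\prod_{\ell\nmid N_0}(1-\ell^{-2})\cdot\Big(\frac{\sqrt N}{2\pi}\Big)^s\Gamma(1+s)\int W(t)t^s\,dt .$$

### 5.2. A twisted first moment

**Lemma 5.2.** Let $\eta=10^{-3}$. For $u\le X^\eta$ prime to $N_0$,
$$\sum_{d\in\mathcal F}L'(E_d,1)\chi_d(u)W\Big(\frac{|d|}X\Big)=\operatorname*{Res}_{s=0}\frac{X^{1+s}H(s)Z(s,u)}{s^2}+O(X^{1-\eta/2}).$$

*Proof.* Replace $L'(E_d,1)$ by $\mathcal A(d)$, and detect squarefree $d$ by $\sum_{b^2\mid d}\mu(b)$.

*Large $b$.* For $b>X^\eta$, write $d=(bb')^2d_*$ with $d_*$ squarefree. On $\operatorname{Re}s=\varepsilon$ we have $L(\frac12+s,d)\ll X^\varepsilon|L(\frac12+s,d_*)|$. By (8) and Cauchy's inequality, these terms contribute
$$\ll X^{1+\varepsilon}\sum_{b>X^\eta}\sum_{b'}(bb')^{-2}\ll X^{1-\eta+\varepsilon}.$$

*Poisson summation.* Let $b\le X^\eta$. In the series for $\mathcal A(d)$ write $n=n_0n_1$, where $n_0\mid N_0^\infty$ and $(n_1,N_0)=1$. Put $\nu=n_1u$. We have $\chi_d(n_0)=\chi_{d_1}(n_0)$, and only terms with $(b,N_0\nu)=1$ survive. Poisson summation gives
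$$\sum_{\substack{d\equiv d_1\,(N_0)\\ b^2\mid d,\ dd_1>0}}\Big(\frac d\nu\Big)V\Big(\frac n{\sqrt N|d|}\Big)W\Big(\frac{|d|}X\Big)
=\frac X{N_0b^2\nu}\sum_{k\in\mathbb Z}\xi_{k,b}(\nu)\,G_k(\nu)\,I\Big(\frac n{\sqrt NX},\frac{kX}{N_0b^2\nu}\Big).$$

Here $I(\alpha,\beta)=\int V(\alpha/t)W(t)e(\mp\beta t)\,dt$. The factor $\xi_{k,b}(\nu)$ has modulus one, depends only on $\nu$ modulo $N_0$, and equals 1 if $k=0$ and $\nu$ is a square. The normalised Gauss sum $G_k(\nu)$ has the following properties [So, Lemma 2.3]:

- It is multiplicative in $\nu$, and $|G_k(\nu)|\le\nu$.
- $G_0(\nu)=\varphi(\nu)$ if $\nu$ is a square, and is zero otherwise.
- $G_k(\ell)=(\frac k\ell)\sqrt\ell$, and $G_k(\ell^j)=0$ for $j\ge v_\ell(k)+2$.

*The terms $k\ne0$.* The functions $I$, $\alpha\,\partial_\alpha I$ and $\beta\,\partial_\beta I$ are all $O_A(\alpha^{-\varepsilon}(1+\alpha)^{-A}(1+|\beta|)^{-A})$. So we may assume $n\le X^{1+\eta}$ and $|\beta|\le X^\eta$. Then
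$$|k|\ll X^{5\eta},\qquad n_1\gg X^{1-4\eta},\qquad n_0\ll X^{5\eta}.$$

Write $n_1=n_2n_3$ with $n_2\mid(ku)^\infty$ and $(n_3,ku)=1$. Then
$$G_k(\nu)=G_k(n_2u)\,\mu^2(n_3)\Big(\frac k{n_3}\Big)\sqrt{n_3},$$
and this vanishes unless $n_2\mid k^2$. There are thus $O(X^{11\eta+\varepsilon})$ choices of $(b,k,n_0,n_2)$. Each contributes $O(X)$ times a sum
$$\sum_{n_3}\mu^2(n_3)\lambda(n_3)g(n_3)\,n_3^{-1}I(\cdot,\cdot)$$
over an interval on which $n_3\gg X^{1-14\eta}$. Here $|g|\le1$, and $g$ has period $N_0b|k|u\ll X^{7\eta}$. By (10) and partial summation, the total is
$$\ll X^{1+18\eta-(1-14\eta)/5+\varepsilon}\ll X^{7/8}.$$

*The terms $k=0$.* Now $\nu$ is a square, so each $b$ contributes $O(X^{1+\varepsilon}/b^2)$. We may therefore extend the sum to all $b$, at a cost of $O(X^{1-\eta+\varepsilon})$. We have
$$\frac{\varphi(\nu)}\nu\sum_{(b,N_0\nu)=1}\frac{\mu(b)}{b^2}=\prod_{\ell\nmid N_0}(1-\ell^{-2})\prod_{\ell\mid\nu}\frac\ell{\ell+1},$$
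and the last product is $\mathbb E[\mathbb X(\nu)]$. So the extended sum equals
$$\frac1{2\pi i}\int_{(2)}X^{1+s}H(s)Z(s,u)\frac{ds}{s^2}.$$
Moving the contour to $\operatorname{Re}s=-1/8$ completes the proof. ∎

### 5.3. Proof of Proposition 5.1

Put $\mathcal L=\log\log X$, $J=2\lceil5\mathcal L\rceil$ and $y=X^{1/\mathcal L^2}$. Let $\Pi$ be the set of primes in $(\ell_0,y]$, where $\ell_0>N_0$ is a large constant. Define
$$S(d)=\sum_{\ell\in\Pi}\frac{\lambda(\ell)}{\sqrt\ell}\Big(\frac d\ell\Big),\qquad e_J(x)=\sum_{j\le J}\frac{x^j}{j!}.$$
Let $S(\mathbb X)$ be the corresponding random sum. Since $J$ is even, $e_J>0$ on $\mathbb R$. Also
$$|e_J(x)-e^x|\le2^{-J}e^{2|x|}\le(\log X)^{-6}e^{2|x|}. \tag{11}$$

For $|t|\le1$, $e_J(tS(d))$ is a linear combination of symbols $(\frac du)$ with $u\le y^J=X^{o(1)}$. The sum of the absolute values of its coefficients is $X^{o(1)}$. We will also use the Rankin–Selberg estimate $\sum_{\ell\le y}\lambda(\ell)^2/\ell=\log\log y+O(1)$.

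*Step 1: $S(d)$ is usually small.* Let $c_J$ be the even part of $e_J$. Then $0\le c_J\le\cosh$, and $c_J(x)$ increases with $|x|$. Sum $c_J(\tau S(d))$ over *all* integers $|d|\le2X$. Each term in its expansion has period $X^{o(1)}$ in $d$. Over a full period, the Legendre symbols at distinct primes are independent and symmetric. So the sum is
$$\ll X\prod_{\ell\in\Pi}\cosh\big(\tau\lambda(\ell)/\sqrt\ell\big)\ll X(\log X)^{\tau^2/2}.$$
By (11), $c_J(\tau^2\mathcal L)\gg(\log X)^{\tau^2}$. Hence $|S(d)|\le\tau\mathcal L$, apart from $O(X(\log X)^{-\tau^2/2})$ values of $d$. For the remaining $d$, (11) gives
$$e_J(-S(d))\gg(\log X)^{-\tau}. \tag{12}$$

*Step 2: a mollified moment.* Put $L_\Pi=\prod_{\ell\in\Pi}L_\ell$. By Lemma 5.2 and independence,
$$\sum_{d\in\mathcal F}L'(E_d,1)\,e_J(-S(d))\,W\Big(\frac{|d|}X\Big)
=\operatorname*{Res}_{s=0}\left(\frac{X^{1+s}H(s)Z(s,1)}{s^2}\cdot\frac{\mathbb E[L_\Pi(s)\,e_J(-S(\mathbb X))]}{\mathbb E[L_\Pi(s)]}\right)+O(X^{1-\eta/3}).$$

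We estimate the residue on the circle $|s|=1/\log X$. For $\ell\in\Pi$ and real $|t|\le2$, Taylor expansion gives
$$\mathbb E[L_\ell(s)]=1+\frac{\lambda(\ell)^2-1}\ell+O(r_\ell),$$
$$\mathbb E\Big[|L_\ell(s)|\,e^{t\lambda(\ell)\mathbb X(\ell)/\sqrt\ell}\Big]=1+\frac{(1+t)^2\lambda(\ell)^2+\lambda(\ell)^2-2}{2\ell}+O(r_\ell).$$
Here $r_\ell=\ell^{-3/2}+\log\ell/(\ell\log X)$, so $\sum_\Pi r_\ell=O(1)$. The first expansion also holds inside the circle, so the denominator has no zeros there. Taking products gives
$$|\mathbb E[L_\Pi(s)]|\asymp1,\qquad\mathbb E\big[|L_\Pi(s)|e^{tS(\mathbb X)}\big]\asymp(\log y)^{((1+t)^2-1)/2}.$$

Using (11) and the cases $t=-1,\pm2$, we obtain
$$\mathbb E\big[|L_\Pi(s)|\,e_J(-S(\mathbb X))\big]\ll(\log y)^{-1/2}+(\log X)^{-6}(\log y)^4\ll\mathcal L\,(\log X)^{-1/2}.$$
So the residue is $O(X\mathcal L(\log X)^{1/2})$. By Lemma 4.1 all terms of the sum have the same sign. Therefore
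$$\sum_{d\in\mathcal F,\ X\le|d|\le2X}|L'(E_d,1)|\,e_J(-S(d))\ll X\mathcal L\,(\log X)^{1/2}.$$

At most $O(X\mathcal L(\log X)^{-\tau})$ terms exceed $(\log X)^{1/2+\tau}$. Together with (12), this proves the proposition. ∎

## 6. Proofs of Theorem A, Corollary B and Theorem C

A non-torsion point of $\mathcal Q$ lies on only one twist, since $f(x(P))$ determines the twisting parameter modulo squares. So Theorem D also bounds the number of twists having a generator $P_d$ with $\hat h(P_d)\le T$ and $h_c(P_d)=0$.

*Proof of Theorem A.* It suffices to treat one family $\mathcal F$ of root number $-1$ and one range $X\le|d|\le2X$. Take $\tau=1/40$. Discard the $O(X(\log X)^{-1/6400})$ values of $d$ that are exceptional in Lemma 4.3 or Proposition 5.1. For every remaining $d$ of analytic rank one, (7) gives
$$\hat h(P_d)\ll X^{1/2}(\log X)^{1/2+3\tau-\mu_G}\ll X^{1/2}(\log X)^{-1/400},$$
because $\mu_G\ge\frac56\log2>0.5776$. By Theorem D, at most $O(X(\log X)^{-1/200})$ of these $d$ have $h_c(P_d)=0$. Summing over families and dyadic ranges proves the first assertion.

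By (II), almost every twist has analytic rank zero or one. In analytic rank zero, $E_d(\mathbb Q)$ is finite and there is nothing to prove. This gives the second assertion. ∎

For $G=\mathbb Z/3$ we have $\mu_G=0.462\ldots<1/2$. This is why that case is excluded.

*Proof of Corollary B.* Parts 1 and 3 follow by applying Theorem A to the finitely many relevant values of $c$.

For part 2, we may assume by (II) that the analytic rank is at most one. In rank zero, $L_p(E_d,1)$ is a non-zero multiple of $L(E_d,1)/\Omega_{E_d}$ by the interpolation formula. In rank one, $L_p(E_d,1)=0$, and $L_p'(E_d,1)$ is a non-zero multiple of the canonical height of a generator. This is the $p$-adic Gross–Zagier theorem; see [PR] and, for both reduction types, [Di, Theorem A]. Now apply part 1. ∎

*Proof of Theorem C.* Take $d_0=1$. Choose the residue class of $d_1$ so that the twists are non-split at $p$, and its sign so that the root number is $-1$. By Lemma 5.2 with $u=1$, the first moment has size $\asymp X\log X$. By (9) and Cauchy's inequality, $\gg X^{1-\varepsilon}$ of the derivatives are non-zero.

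For the upper bound, take any family of root number $-1$. By (9), only $O(X^{2/3+\varepsilon})$ of its members with $|d|\le X$ have $|L'(E_d,1)|>X^{1/6}$. The other members of analytic rank one have $\hat h(P_d)\ll X^{2/3}$, by (6). By the second part of Theorem D, only $O(X^{2/3})$ of them have $h_c(P_d)=0$ for the Tate splitting $c$. ∎

## 7. Proof of Theorem E

This theorem is an analogue of Waldschmidt's half-rank bound for Leopoldt's conjecture [Wa]. We use an interpolation determinant in the sense of Laurent. Positivity of the Néron–Tate height takes the place of a zero estimate.

Assume $r\ge1$. Let $\langle\ ,\ \rangle$ be the bilinear form with $\langle P,P\rangle=h_0(P)$. Let $U$ be the $\mathbb Q_p$-span of the linear forms $z$ and $\langle\cdot,Q\rangle$, for $Q\in E(\mathbb Q)$. Put $n=\dim U\ge1$. By (3), every $h_c$ has rank at least $n-1$. So it suffices to prove $r\le2n$.

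*Step 1: an integer kernel.* Let $B(P)>0$ be the denominator of $x(P)$, and put $B(O)=0$. Let $\Gamma=M\cdot E(\mathbb Q)$, with $M$ sufficiently divisible. Then $\Gamma$ is free of rank $r$, and (1) and (2) give $B(P)=\sigma(z(P))^2\exp h_0(P)$ on $\Gamma$. There is no sign ambiguity, because $\psi_j^2(x(P))>0$ at non-torsion rational points. Hence, for $P,Q\in\Gamma$,
$$B(P+Q)=\exp h_0(P)\cdot\exp h_0(Q)\cdot\sigma\big(z(P)+z(Q)\big)^2\exp\big(2\langle P,Q\rangle\big). \tag{13}$$
The first two factors are $p$-adic units.

Let $u_1,\dots,u_n$ be a basis of the lattice $\{u\in U:u(\Gamma)\subset p\mathbb Z_p\}$. When $M$ is divisible by a high power of $p$, so are the coordinates of $z$ and $2\langle\cdot,Q\rangle$ in this basis. So for each $Q\in\Gamma$, the product of the last two factors in (13) is a power series over $\mathbb Z_p$ in $u_1(P),\dots,u_n(P)\in p\mathbb Z_p$.

For $P_1,\dots,P_L\in\Gamma$, put $\mathcal D=\det\big(B(P_i+P_j)\big)\in\mathbb Z$. Remove the unit factors and expand each column in monomials in the $u_i$. Only terms with $L$ distinct monomials survive. The sum of their degrees is $\gg L^{1+1/n}$ for large $L$, so
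$$v_p(\mathcal D)\gg L^{1+1/n}. \tag{14}$$

*Step 2: non-vanishing.* Fix a non-zero $P_0\in\Gamma$. Since $2P_0\neq O$, there is a constant $C$ such that, for every $P\in\Gamma$, some $P'\in\{P,P+P_0\}$ satisfies $|x(2P')|\le C$.

Fix a large integer $D$. Let $P_1,\dots,P_L$ be the points $P'$ obtained from the $P\in D\Gamma$ with $\hat h(P)\le K^2$. Then $L\asymp K^r$ as $K\to\infty$.

We always have $B(P)\ll e^{\hat h(P)}$, and $B(P)\gg e^{\hat h(P)}$ if $|x(P)|\le C$. By the parallelogram law, the real matrix
$$\Big(B(P_i+P_j)\,e^{-2\hat h(P_i)-2\hat h(P_j)}\Big)_{i,j}$$
has diagonal entries $\gg1$ and off-diagonal entries $\ll e^{-\hat h(P_i-P_j)}$. These constants do not depend on $D$ or $K$. For large $D$, the off-diagonal sum in each row is therefore
$$\ll\sum_{0\ne R\in\Gamma}e^{-D^2\hat h(R)/4},$$
which tends to zero as $D\to\infty$. So for one fixed large $D$ the matrix is strictly diagonally dominant, and $\mathcal D\neq0$ for every $K$.

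*Step 3: conclusion.* We have $\log|\mathcal D|\ll LK^2$. Comparing with (14) gives $K^{r/n}\ll K^2$. Letting $K\to\infty$ yields $r\le2n$. ∎
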